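# The max inequality for spectral invariants and Poisson brackets of covers with bounded multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the question whether the spectral invariant of a sum of disjointly supported Hamiltonians is bounded by the largest invariant of a summand. This *max inequality* is false on $S^2$ and on every closed symplectic manifold of dimension $2n\ge4$, where it fails by a factor arbitrarily close to $n$. The proof rests on an existence theorem, with energy bound, for Floer half-cylinders through a prescribed point. For nonnegative Hamiltonians, on the other hand, we prove the max inequality, as an equality, with no condition on the manifold or on the shape of the supports. From this we deduce the bound in Polterovich's Poisson bracket conjecture, in all dimensions, for covers of bounded multiplicity.

**Contents**

§1. Introduction and the main results
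§2. The energy identity and spectral invariants re-visited
§3. An existence theorem on the half-cylinder
§4. Construction of the disjointly supported Hamiltonians
§5. The case with $F_i\ge0$
§6. Pants product and partitions of unity

## §1. Introduction and the main results

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. To a Hamiltonian $H:S^1\times M\to\mathbb R$ and a nonzero quantum homology class $a$, Schwarz [Sc] and Oh [Oh2] attach a spectral invariant $c(a;H)$. We choose signs so that it increases with $H$, and write $c(H)=c([M];H)$. The support of $H$ is the closure of the union of the supports of the functions $H_t$.

If $F_1,\dots,F_N$ have pairwise disjoint supports, the triangle inequality gives
$$c(F_1+\dots+F_N)\le c(F_1)+\dots+c(F_N).\tag{1.1}$$
The *max inequality* is the assertion
$$c(F_1+\dots+F_N)\le\max_i c(F_i).\tag{1.2}$$

Estimates of this kind first arose in Polterovich's work on quantum noise [Po2], and were developed by Seyfaddini [Se] and Ishikawa [Is]. Humilière, Le Roux and Seyfaddini [HLS] proved (1.2), with equality, when $M$ is aspherical and the supports lie in disjoint incompressible Liouville domains. They also showed that equality can fail on $S^2$. This left the question whether the inequality always holds. Tanny [Ta] proved it for several further classes of domains with contact type boundary. Buhovsky and Tanny [BT] proved it when the supports have sufficiently large disjoint tubular neighbourhoods. We answer the question in the negative.

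**Theorem I.** *Let $n\ge2$ and $0<\epsilon<1$. For every sufficiently small $\delta>0$ there are Hamiltonians $F_1,\dots,F_n$ on $M$, with pairwise disjoint supports in a Darboux ball, such that*
$$|S|\,\delta\ \le\ c\Big(\sum_{j\in S}F_j\Big)\ \le\ (1+\epsilon)\,|S|\,\delta\tag{1.3}$$
*for every set $S$ of indices. On $S^2$, (1.3) holds for a pair of disjointly supported autonomous Hamiltonians.*

Thus (1.2) fails on every closed symplectic manifold other than the surfaces of positive genus, about which the theorem says nothing. Moreover (1.1) is optimal for $N\le n$, so no universal constant can repair (1.2).

The failure is due entirely to changes of sign.

**Theorem II.** *Let $F_1,\dots,F_N$ be nonnegative Hamiltonians on $M$ with pairwise disjoint supports. Then for every $a\neq0$,*
$$c(a;F_1+\dots+F_N)=\max_i c(a;F_i).\tag{1.4}$$

Let $\gamma$ be the spectral norm. Let $e_\gamma(U)$ be the infimum of $\gamma(\psi)$ over the Hamiltonian diffeomorphisms $\psi$ that displace $\overline U$. It is at most the Hofer displacement energy $e(U)$. Theorem II implies that disjointly supported Hamiltonians of arbitrary sign satisfy
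$$c(F_1+\dots+F_N)\le\max_i e_\gamma(\operatorname{supp}F_i).\tag{1.5}$$

The main reason for studying (1.2) has been its bearing on partitions of unity. Let $\mathcal U=\{U_1,\dots,U_N\}$ be an open cover of $M$ by displaceable sets, and let $f=(f_i)$ be a subordinate partition of unity. Put
$$pb(f)=\max_{x,y\in[-1,1]^N}\Big\|\Big\{\sum_i x_if_i,\sum_j y_jf_j\Big\}\Big\|,\qquad pb(\mathcal U)=\inf_f pb(f),$$
where $\|\cdot\|$ is the uniform norm. Write $e(\mathcal U)=\max_ie(U_i)$, and define $e_\gamma(\mathcal U)$ likewise. Polterovich's Poisson bracket conjecture is the inequality $pb(\mathcal U)\ge C/e(\mathcal U)$, with $C>0$ depending only on $(M,\omega)$.

For surfaces it was proved by Buhovsky, Logunov and Tanny [BLT]; see also [Pa]. In higher dimensions, the known bounds for arbitrary displaceable covers decay with the number of sets [EPZ], [Po1]. Those of [Po2], [Se], [Is], [Ta], [BT] decay with the *degree*, the largest number of sets that meet a single set. They also need geometric hypotheses on the sets.

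We remove these hypotheses and replace the degree by the *multiplicity*
$$d=\max_{x\in M}\#\{i: x\in U_i\}.$$
A bound on the degree bounds the multiplicity, but not conversely.

**Theorem III.** *For every integer $m\ge2$ there is a point $x\in M$ with*
$$\sum_i\Big(f_i(x)-\frac1m\Big)_+\ \le\ (m-1)\sqrt{2\,e_\gamma(\mathcal U)\,pb(f)}.\tag{1.6}$$
*In particular, every displaceable cover of multiplicity $d$ satisfies*
$$pb(\mathcal U)\ \ge\ \frac1{32\,d^2\,e_\gamma(\mathcal U)}\ \ge\ \frac1{32\,d^2\,e(\mathcal U)}.\tag{1.7}$$

So the conjectured bound holds for covers of bounded multiplicity, with a constant independent of $M$. We do not claim it for covers of unbounded multiplicity.

Our Theorem 3.1 is a Lagrangian analogue of the existence theorem in Oh's paper [Oh1]. There an identity in Floer homology forces a solution of Floer's equation to pass through a prescribed point. The solution starts at a generator of an *almost optimal* cycle, so that its energy is bounded by spectral invariants. Oh compares this bound with the area needed to leave a ball. We put a Lagrangian boundary condition through the point and use the boundary term of the energy identity instead. This gives the lower bound in (1.3). The curvature term of the energy identity, also central in [Oh1], has a sign in §5, and the Poisson bracket in §6 can be viewed as such a term.

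Floer theory with Lagrangian boundary below the bubbling threshold goes back to Chekanov [Ch], and half-cylinder counts like ours appear in the work of Albers [Al] and Kerman [Ke]. The acyclicity argument in §5 is Varolgunes' proof of the Mayer–Vietoris property [Va], in its simplest case. Mak, Sun and Varolgunes [MSV] used that property to show that a union of two Poisson commuting non-heavy sets is not heavy, which is an asymptotic counterpart of Theorem II.

## §2. The energy identity and spectral invariants re-visited

We define $X_H$ by $\omega(X_H,\cdot)=-dH$, and the action of a capped loop by
$$\mathcal A_H([z,w])=\int_0^1H_t(z(t))\,dt-\int w^*\omega .$$
For nondegenerate $H$, the complex $CF_*(H)$ consists of the formal sums of capped periodic orbits with finitely many terms above any given action. We grade it so that $[M]$ has degree $2n$. The *level* $\lambda(\alpha)$ of a chain is the largest action occurring in it. Then $c(a;H)$ is the infimum of the levels of the cycles representing $a$. It extends by continuity to degenerate $H$.

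We work over $\mathbb Q$, with the usual virtual counts when $M$ is not semipositive (see [FOOO], [Va]). Beyond the existence of continuation maps and their chain homotopies, we use two properties of these counts. An empty compactified moduli space contributes zero. One that consists of finitely many regular unbroken solutions contributes their signed number.

Let $H^\tau$ be a family of Hamiltonians, and let $u$ solve
$$\partial_\tau u+J\big(\partial_tu-X_{H^\tau}(u)\big)=0.\tag{2.1}$$
Cap the loops $u(\tau)=u(\tau,\cdot)$ continuously in $\tau$. Differentiating the action along $u$ gives the energy identity (compare [Oh1, Lemma 2.1])
$$\mathcal A_{H^{\tau_0}}(u(\tau_0))-\mathcal A_{H^{\tau_1}}(u(\tau_1))=\iint|\partial_\tau u|^2-\iint(\partial_\tau H^\tau)(u).\tag{2.2}$$
The integrals are over $[\tau_0,\tau_1]\times S^1$. The first is the energy $E(u)$, and the second is the curvature term.

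We recall the following facts. Here $H\#K$ generates $\phi_H^t\phi_K^t$, and $\overline H$ generates $(\phi_H^t)^{-1}$.

* **(P1)** $c(0)=0$, and $\int_0^1\min(H_t-K_t)\,dt\le c(a;H)-c(a;K)\le\int_0^1\max(H_t-K_t)\,dt$.
* **(P2)** $c(a;H)$ depends only on the class of the flow in $\widetilde{\mathrm{Ham}}(M,\omega)$ and on $\int_0^1\!\int_MH_t\,\omega^n\,dt$.
* **(P3)** $c(H\#K)\le c(H)+c(K)$. This is the level estimate for the pants product.
* **(P4)** For nondegenerate $H$, the number $c(a;H)$ is the action of a capped orbit.
* **(P5)** Let $H$ be nondegenerate and $\sigma>0$. Every boundary $\alpha\in CF_*(H)$ has a primitive of level at most $\lambda(\alpha)+\int_0^1(\max H_t-\min H_t)\,dt+\sigma$.

For (P1)–(P4) see [Oh2], [U1] and [FOOO]. Property (P5) is the bound of the boundary depth by the Hofer norm [U3]. The spectral norm $\gamma(\psi)$ is the infimum of $c(K)+c(\overline K)$ over all $K$ generating $\psi$.

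The next lemma is also known; see [EPZ] and [U2]. We include the short proof.

**Lemma 2.1.**

1. *For autonomous $A$ and $B$, $\ c(A+B)\le c(A)+c(B)+\frac12\|\{A,B\}\|$.*
2. *For every $H$, $\ c(H)\le e_\gamma(\operatorname{supp}H)$.*

*Proof.* We have $(A\#B)_t=A+B\circ\phi_A^{-t}$ and $\|B\circ\phi_A^{-t}-B\|\le t\|\{A,B\}\|$. So (1) follows from (P1) and (P3).

For (2), let $\phi^1_K$ displace $\operatorname{supp}H$. We may perturb $K$ to be nondegenerate. The periodic orbits of $K\#sH$ start outside $\operatorname{supp}H$. They are therefore the orbits of $K$, with the same linearizations and actions. By (P4), the continuous function $s\mapsto c(K\#sH)$ takes countably many values, so it is constant. Hence
$$c(H)\le c(\overline K)+c(K\#H)=c(\overline K)+c(K).\qquad\square$$

## §3. An existence theorem on the half-cylinder

Fix a Lagrangian torus $L_0\subset M$ and a compatible almost complex structure $J_0$. By Gromov compactness there are $\hbar>0$ and a $C^\infty$-neighbourhood of $(L_0,J_0)$ with the following property. For $(L,J)$ in this neighbourhood, there is no non-constant $J$-holomorphic sphere, and no non-constant $J$-holomorphic disc with boundary on $L$, of area at most $\hbar$. All pairs $(L,J)$ in this section lie in this neighbourhood. We orient moduli spaces using a spin structure on $L$.

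Fix $q\in L$. For a generator $x=[z,w]$ of $CF_*(H)$, let $\mathcal M(x;q)$ be the space of finite energy maps $u:(-\infty,0]\times S^1\to M$ with
$$\begin{cases}\partial_\tau u+J(\partial_tu-X_H(u))=0,\\ u(-\infty)=z,\quad u(0,t)\in L,\quad u(0,0)=q,\\ \text{the disc } w\#u\text{ has area }0\text{ and Maslov index }0.\end{cases}\tag{3.1}$$
Here $J$ depends on $t$, and also on $\tau$ near the boundary. For generic data, $\mathcal M(x;q)$ is a manifold of dimension $\deg x-2n$. By (2.2) and the last line of (3.1),
$$E(u)=\mathcal A_H(x)-\int_0^1H_t(u(0,t))\,dt.\tag{3.2}$$

The following is our counterpart of [Oh1, Theorem II].

**Theorem 3.1.** *Let $(H,J)$ be generic, with $\|H\|<\hbar/4$. For every $\sigma>0$ there are a generator $x$ and a solution $u\in\mathcal M(x;q)$ with*
$$E(u)\le c(H)-\int_0^1\min_LH_t\,dt+\sigma.\tag{3.3}$$

*Proof.* Suppose that $\mathcal A_H(x)\le3\hbar/4$. By (3.2), all elements of $\mathcal M(x;q)$ have energy less than $\hbar$. No sphere or disc can bubble off, so this space is compact up to breaking at $-\infty$.

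For such $x$ of degree $2n$, let $\theta(x)$ be the signed count of $\mathcal M(x;q)$. By (3.2) again, $\theta(x)=0$ if $\mathcal A_H(x)\le-\hbar/4$. So $\theta$ extends to a $\mathbb Q$-linear function on the chains of degree $2n$ and level at most $3\hbar/4$. Counting the ends of the one-dimensional spaces $\mathcal M(y;q)$ gives
$$\theta(\partial\beta)=0\qquad\text{whenever }\lambda(\beta)\le3\hbar/4.\tag{3.4}$$
The Floer trajectories that enter this count have energy less than $\hbar$, so they are counted in the classical way.

Next we evaluate $\theta$ on one cycle. Choose a nondecreasing cut-off function $\rho$ that vanishes for $\tau\le0$ and equals $1$ for $\tau\ge1$. The Piunikhin–Salamon–Schwarz cycle $\alpha_0$, which represents $[M]$, counts the solutions of (2.1) with $H^\tau=\rho(\tau)H$ on the plane $\{-\infty\}\cup(\mathbb R\times S^1)$. By (2.2), we have $\lambda(\alpha_0)\le\|H\|$. Also by (2.2), the planes ending at generators of action greater than $-\hbar/4$ have energy less than $\hbar/2$. We claim that
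$$\theta(\alpha_0)=\pm1.\tag{3.5}$$

For $R\ge0$, consider the same equation on the disc $\{-\infty\}\cup((-\infty,R]\times S^1)$. Impose boundary on $L$, area and Maslov index zero, and $u(R,0)=q$. By (2.2),
$$E(u)=\iint\rho'(\tau)H_t(u)-\rho(R)\int_0^1H_t(u(R,t))\,dt\le2\|H\|<\hbar/2 .$$
So there is no bubbling in this one-parameter family. At $R=0$ the only solution is the constant disc at $q$, which is regular. As $R\to\infty$, the solutions break into a plane and an element of some $\mathcal M(x;q)$. These pairs are counted by $\theta(\alpha_0)$, which proves (3.5).

Now choose a cycle $\alpha$ representing $[M]$ with $\lambda(\alpha)\le c(H)+\sigma$. We may assume $\sigma$ to be small. Since $c(H)\le\|H\|$, property (P5) gives $\alpha-\alpha_0=\partial\beta$ with
$$\lambda(\beta)\le3\|H\|+2\sigma\le3\hbar/4 .$$
By (3.4) and (3.5), $\theta(\alpha)\ne0$. Hence $\mathcal M(x;q)$ is nonempty for some generator $x$ occurring in $\alpha$. Since $\mathcal A_H(x)\le c(H)+\sigma$, the identity (3.2) yields (3.3). $\square$

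Energy is nonnegative. Letting $\sigma\to0$, and removing the genericity assumption by (P1), we obtain the following.

**Corollary 3.2.** *For all $L$ sufficiently close to $L_0$, and all $H$ with $\|H\|<\hbar/4$,*
$$c(H)\ge\int_0^1\min_LH_t\,dt .$$

It is important that $\hbar$ does not depend on how thin the support of $H$ is.

## §4. Construction of the disjointly supported Hamiltonians

We shall take $n$ commuting functions, each equal to $\delta$ on one Lagrangian torus. We then make their supports disjoint by composing their flows with contractible loops. The loops come from the following cut-off construction.

**Lemma 4.1.** *Let $B\subset\mathbb C^n$ be a ball centred at $0$, and let $G\subset U(n)$ be a compact, connected, simply connected subgroup. Let $K$ be a quadratic form whose flow is a $1$-periodic loop in $G$. Let $\kappa\in C_c^\infty(B)$ be $G$-invariant and equal to $1$ on an invariant open set $W$.*

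*Then there is a contractible Hamiltonian loop $\ell_t$, based at the identity, whose Hamiltonian $\Lambda$ satisfies*
$$\operatorname{supp}\Lambda\subset\operatorname{supp}\kappa,\qquad\Lambda_t|_W=K|_W,\qquad\int_0^1\!\!\int_B\Lambda_t\,\omega^n\,dt=0 .$$

*Proof.* Choose a smooth map $g:[0,1]\times S^1\to G$ with $g_{0,t}=g_{s,0}=1$ and $g_{1,t}=\phi_K^t$. Let $Y_{s,t}$ be the quadratic forms generating the paths $s\mapsto g_{s,t}$. For each $t$, let $s\mapsto\ell_{s,t}$ be the flow of $\kappa Y_{s,t}$. Then $\ell_{s,t}$ is a based null-homotopy of the loop $\ell_t=\ell_{1,t}$.

By the formula for the variation of a flow with a parameter, $\ell_t$ is generated by the Hamiltonian $\Lambda$ with
$$\Lambda_t\circ\ell_t=\int_0^1(\kappa\,\partial_tY_{s,t})\circ\ell_{s,t}\,ds.\tag{4.1}$$
The maps $\ell_{s,t}$ preserve $\operatorname{supp}\kappa$, which gives the first assertion.

On $W$ we have $\ell_{s,t}=g_{s,t}$. So on $W$ the function $\Lambda_t$ agrees with the one defined by (4.1) for $\kappa\equiv1$. The latter is a quadratic form generating $g_{1,t}$, hence equals $K$.

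Finally, (4.1) shows that $\int_B\Lambda_t\,\omega^n$ is the $t$-derivative of the periodic function $\int_0^1\!\int_B\kappa Y_{s,t}\,\omega^n\,ds$. This gives the last assertion. $\square$

*Proof of Theorem I.* Put $I_l=\pi|z_l|^2$, and fix a Darboux ball $B=\{I_1+\dots+I_n<R\}$ in $M$. Define
$$K_0=I_1+\dots+I_n-\frac R2,\qquad K_j=(n-j)I_j-(I_{j+1}+\dots+I_n)\quad(1\le j<n).$$
For $1\le j<n$, let $G_j=SU(n-j+1)$ act on the coordinates $z_j,\dots,z_n$. This group preserves $K_0,\dots,K_{j-1}$, and the flow of $K_j$ is a $1$-periodic loop in it.

The functions $K_0,\dots,K_{n-1}$ are affine coordinates on the space of the actions $(I_l)$. So for small $\delta\ge0$ the set
$$L_\delta=\{K_0=0,\ K_1=\dots=K_{n-1}=\delta\}$$
is a Lagrangian torus. As $\delta\to0$ it tends to the torus $L_0$, on which all $I_l$ equal $R/2n$. Take $\delta>0$ so small that Corollary 3.2 applies to $L_\delta$, and that $2n\delta<\hbar/4$ and $\delta<R/2$.

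Put $y_0=K_0$ and $y_l=K_l-\delta$ for $1\le l<n$. Let
$$V_j(r)=\{|y_0|<r,\dots,|y_j|<r\},\qquad r_j=2^{-j}\epsilon\delta .$$
Choose a smooth $b:\mathbb R\to[0,1]$, supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. Define
$$\kappa_j=\prod_{l=0}^{j-1}b(y_l/r_j)\quad(1\le j\le n),$$
$$H_j=\kappa_j\,b(y_j/r_j)\,K_j\quad(1\le j<n),\qquad H_n=\delta\,\kappa_n .$$
The $H_j$ are functions of the $I_l$, so they Poisson commute. They satisfy
$$0\le H_j\le(1+\epsilon)\delta,\qquad H_j|_{L_\delta}=\delta .$$
Corollary 3.2 and (P1) therefore give
$$|S|\,\delta\le c\Big(\sum_{j\in S}H_j\Big)\le(1+\epsilon)|S|\,\delta.\tag{4.2}$$

For $j<n$, apply Lemma 4.1 to $G_j$, $K_j$, $\kappa_j$ and $W=V_{j-1}(r_j)$. We obtain a loop $\ell^j_t$ with Hamiltonian $\Lambda^j$. Set
$$F_{j,t}=(H_j-\Lambda^j_t)\circ\ell^j_t\quad(j<n),\qquad F_n=H_n .$$
For $j<n$, the Hamiltonian $F_j$ generates $(\ell^j_t)^{-1}\phi^t_{H_j}$. So for every $j$, the Hamiltonians $F_j$ and $H_j$ define the same element of $\widetilde{\mathrm{Ham}}(M,\omega)$ and have the same integral.

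We check the supports. First,
$$\operatorname{supp}F_j\subset\operatorname{supp}\kappa_j\subset V_{j-1}(2r_j).$$
For $j<n$ we have $H_j=K_j=\Lambda^j_t$ on the open set $V_j(r_j)$. This set is invariant under the flow of $K_j$, so $F_j$ vanishes on it. For $k>j$ we have $2r_k\le r_j$, and hence
$$\operatorname{supp}F_k\subset V_{k-1}(2r_k)\subset V_j(r_j).$$
The supports of $F_1,\dots,F_n$ are thus pairwise disjoint.

It follows that $\sum_{j\in S}F_j$ generates the product of the flows of its summands. The same is true of $\sum_{j\in S}H_j$, since the $H_j$ commute. By (P2), the two sums have the same spectral invariant, and (4.2) becomes (1.3).

On $S^2$, let $K$ be the height function of mean zero whose time-one flow makes two full turns. This loop is contractible. With $b$ and $r_j$ as above, put
$$H_1=b\Big(\frac{K-\delta}{r_1}\Big)K,\qquad H_2=\delta\,b\Big(\frac{K-\delta}{r_2}\Big),\qquad F_1=H_1-K,\qquad F_2=H_2 .$$
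Then $F_1$ vanishes on the open set $\{|K-\delta|<r_1\}$, which contains $\operatorname{supp}F_2$. The same argument, with $L_\delta=\{K=\delta\}$, proves (1.3). $\square$

## §5. The case with $F_i\ge0$

We now prove Theorem II. The inequality $\ge$ in (1.4) follows from (P1). For the other inequality, induction reduces the proof to two nonnegative Hamiltonians $F$ and $G$ with disjoint supports.

We first perturb them. Choose a Morse function $k$ that is negative on $\operatorname{supp}F$, is positive on $\operatorname{supp}G$, and has $0$ as a regular value. After rescaling, $|k|>2$ on both supports and at all critical points. Put
$$M_-=\{k<-1\},\qquad M_+=\{k>1\},\qquad h=\epsilon k .$$
For small $\epsilon>0$, the $1$-periodic orbits of $h$ are the critical points of $k$, and they are nondegenerate.

Add to $F$ a small function of $k$ that is positive on $M_-$ and zero elsewhere. Call the result $F'$. The flow of $h+F'$ agrees with that of $h$ on the invariant set $\{k\ge-1\}$. It has no $1$-periodic orbit on $\{k=-1\}$, so its $1$-periodic orbits in $M_-$ form a compact set. A further small perturbation of $F'$, compactly supported in $M_-$, makes these orbits nondegenerate and keeps $F'$ positive on $M_-$.

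Define $G'$ in the same way, using $M_+$. We may assume that $\|F'-F\|<\epsilon$ and $\|G'-G\|<\epsilon$. The four Hamiltonians
$$H_{ij}=h+iF'+jG',\qquad i,j\in\{0,1\},$$
are nondegenerate, and each of their $1$-periodic orbits lies in $M_-$ or in $M_+$. The orbits in $M_-$, and their actions, do not depend on $j$. Those in $M_+$ do not depend on $i$.

Write $C_{ij}=CF_*(H_{ij})$. We use (2.1) with $J$ independent of $\tau$, and with
$$H^\tau=h+\rho_1(\tau)F'+\rho_2(\tau)G',\qquad\rho_1'\le0,\quad\rho_2'\le0.\tag{5.1}$$
Letting just one of $\rho_1,\rho_2$ pass from $1$ to $0$ gives the continuation maps
$$C_{11}\xrightarrow{\Phi_1}C_{10}\xrightarrow{\Psi_1}C_{00},\qquad C_{11}\xrightarrow{\Phi_2}C_{01}\xrightarrow{\Psi_2}C_{00}.$$
Letting both pass from $1$ to $0$, and translating one against the other, gives a map $\Theta:C_{11}\to C_{00}$ with
$$\partial\Theta+\Theta\partial=\Psi_2\Phi_2-\Psi_1\Phi_1 .$$
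Hence $T=C_{11}\oplus C_{10}\oplus C_{01}\oplus C_{00}$ is a complex with differential
$$D(x,y_1,y_2,z)=\big(\partial x,\ \Phi_1x-\partial y_1,\ \Phi_2x-\partial y_2,\ \Theta x+\Psi_1y_1-\Psi_2y_2+\partial z\big).$$
The level of an element of $T$ is the largest level of a component.

**Proposition 5.1** (compare [Va])**.** *Every cycle $\xi\in T$ has a primitive of level at most $\lambda(\xi)$.*

*Proof.* For a solution from $x^-$ to $x^+$ with the data (5.1), the identity (2.2) reads
$$\mathcal A(x^-)-\mathcal A(x^+)=E(u)+\iint\big(|\rho_1'|F'+|\rho_2'|G'\big)(u).\tag{5.2}$$
All terms on the right are nonnegative. For a broken configuration these identities add, and each bubble adds a positive area. So $D$ does not raise the action.

Consider a configuration that does not lower the action. By (5.2) it has no bubbles, and it is stationary at a single periodic orbit. If $\rho_1$ changes, then $F'$ vanishes along this orbit, so the orbit lies in $M_+$. If $\rho_2$ changes, it lies in $M_-$.

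In particular, no such configuration contributes to $\Theta$, and none contributes to $\partial$. For the continuation maps, the stationary solutions just described are regular. Indeed, near them the equation is independent of $\tau$, and the orbit is nondegenerate. Each contributes $\pm1$.

Write $D=D_0+D'$, where $D_0$ is the part that preserves the action. We have shown that, up to sign, $D_0$ has exactly the following entries:

* a generator of $C_{i1}$ lying in $M_-$ goes to the same generator of $C_{i0}$;
* a generator of $C_{1j}$ lying in $M_+$ goes to the same generator of $C_{0j}$.

Thus $D_0$ matches all generators of $T$ in pairs. Let $P$ invert $D_0$ on the target of each pair and vanish on its source. Then $P$ preserves the action, and $D_0P+PD_0=1$.

The matrix of $D'$ over the Novikov ring is finite. So there is $\epsilon_0>0$ such that $D'$ lowers the level by at least $\epsilon_0$. Consequently $DP+PD=1+Q$, where $Q$ commutes with $D$ and lowers the level by at least $\epsilon_0$. The series $(1+Q)^{-1}=\sum_{r\ge0}(-Q)^r$ converges. The chain $P(1+Q)^{-1}\xi$ is the required primitive. $\square$

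*Proof of Theorem II.* Let $s>\max\{c(a;H_{10}),c(a;H_{01})\}$. Choose cycles $\alpha_1\in C_{10}$ and $\alpha_2\in C_{01}$ that represent $a$ and have level less than $s$. Their images in $C_{00}$ are homologous. By (P5), applied to $H_{00}=\epsilon k$, there is $\beta\in C_{00}$ with
$$\Psi_1\alpha_1-\Psi_2\alpha_2+\partial\beta=0,\qquad\lambda(\beta)\le s+2\epsilon\|k\| .$$
So $(0,\alpha_1,\alpha_2,\beta)$ is a cycle in $T$. By Proposition 5.1 it equals $D(x,y_1,y_2,z)$ with $\lambda(x)\le s+2\epsilon\|k\|$.

The first two components of this equation say that $\partial x=0$ and that $\Phi_1x$ is homologous to $\alpha_1$. Therefore $x$ represents $a$, and
$$c(a;H_{11})\le\max\{c(a;H_{10}),c(a;H_{01})\}+2\epsilon\|k\| .$$
Let $\epsilon\to0$ and use (P1). $\square$

To deduce (1.5), bound each $F_i$ from above by a nonnegative function supported in an arbitrarily small neighbourhood of $\operatorname{supp}F_i$. Then apply (P1), Theorem II and Lemma 2.1(2).

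## §6. Pants product and partitions of unity

The usual way to apply a max inequality to a cover, due to Polterovich [Po2], is to colour the sets so that those of one colour are disjoint. The number of colours is controlled by the degree, but not by the multiplicity.

We replace the colouring as follows. At each point of $M$, lay the values $f_1,\dots,f_N$ end to end on $[0,1]$, and sweep this interval in $m$ equal steps. From each subinterval we collect only the length in excess of $1/m$. Then at most one index contributes at each step.

**Lemma 6.1.** *Let $m\ge2$ and $\epsilon>0$. There are smooth functions $0=A_1\le A_2\le\dots\le A_m$ on $M$ with the following properties.*

1. *Each $A_{k+1}-A_k$ is a sum of nonnegative smooth functions $B_{1,k},\dots,B_{N,k}$ with pairwise disjoint supports, and $\operatorname{supp}B_{i,k}\subset U_i$.*
2. *$\|\{A_k,A_{k+1}\}\|\le pb(f)$.*
3. *$A_m\ge\sum_i\big(f_i-\frac1m-4\epsilon\big)_+$.*

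*Proof.* Put $\eta=1/m$, $S_0=0$ and $S_i=f_1+\dots+f_i$. Choose a smooth nonincreasing function $w$, equal to $1$ on $(-\infty,-\epsilon]$ and to $0$ on $[0,\infty)$. Let $w_k(s)=w(s-k\eta)$. Choose also a smooth function $\psi$ with
$$0\le\psi'\le1,\qquad\psi=0\ \text{ on }(-\infty,\eta+2\epsilon],\qquad\psi(s)\ge s-\eta-3\epsilon .$$
Define
$$l_{i,k}=\int_{S_{i-1}}^{S_i}w_k(s)\,ds,\qquad A_k=\sum_i\psi(l_{i,k}),\qquad B_{i,k}=\psi(l_{i,k+1})-\psi(l_{i,k}).$$
Since $l_{i,1}\le\eta$, we have $A_1=0$. Since $w_{k+1}\ge w_k$, we have $B_{i,k}\ge0$. Since $l_{i,m}\ge f_i-\epsilon$, property (3) holds.

If $S_i\le k\eta-\epsilon$, then $l_{i,k}=l_{i,k+1}=f_i$. If $S_{i-1}\ge k\eta-2\epsilon$, then $l_{i,k}\le l_{i,k+1}\le\eta+2\epsilon$. In both cases $B_{i,k}=0$. Hence
$$\operatorname{supp}B_{i,k}\subset\{S_{i-1}\le k\eta-2\epsilon\}\cap\{S_i\ge k\eta-\epsilon\}.\tag{6.1}$$
For fixed $k$ the closed sets in (6.1) are pairwise disjoint, because $S_i\le S_{j-1}$ for $i<j$. On the $i$-th set we have $f_i\ge\epsilon$, so it lies in $U_i$. This proves (1).

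For (2), we compute
$$dl_{i,k}=w_k(S_i)\,df_i-\big(w_k(S_{i-1})-w_k(S_i)\big)\,dS_{i-1}.$$
Thus $dA_k=\sum_jx_{j,k}\,df_j$, where
$$x_{j,k}=\psi'(l_{j,k})\,w_k(S_j)-\sum_{i>j}\psi'(l_{i,k})\big(w_k(S_{i-1})-w_k(S_i)\big).$$
The first term lies in $[0,1]$. So does the sum, because the differences in it are nonnegative and add up to at most $1$. Hence $|x_{j,k}|\le1$. At each point of $M$ we therefore have
$$|\{A_k,A_{k+1}\}|=\Big|\sum_{i,j}x_{i,k}\,x_{j,k+1}\{f_i,f_j\}\Big|\le pb(f).\qquad\square$$

*Proof of Theorem III.* Let $\mu>0$. Theorem II, Lemma 6.1(1) and Lemma 2.1(2) give
$$c\big(\mu(A_{k+1}-A_k)\big)=\max_ic(\mu B_{i,k})\le e_\gamma(\mathcal U).$$
We apply Lemma 2.1(1) to $\mu A_k$ and $\mu(A_{k+1}-A_k)$. By Lemma 6.1(2),
$$c(\mu A_{k+1})\le c(\mu A_k)+e_\gamma(\mathcal U)+\tfrac12\mu^2\,pb(f).$$
Sum these $m-1$ inequalities. Since $c(\mu A_1)=0$ and $c(\mu A_m)\ge\mu\min A_m$, we obtain
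$$\min_MA_m\le(m-1)\Big(\frac{e_\gamma(\mathcal U)}\mu+\frac\mu2\,pb(f)\Big).$$
Take the infimum over $\mu$, use Lemma 6.1(3), and let $\epsilon\to0$. This proves (1.6).

Suppose finally that $\mathcal U$ has multiplicity $d$, and take $m=2d$. At most $d$ of the functions $f_i$ are nonzero at any point. So the left side of (1.6) is at least $1-d/m=1/2$. Therefore
$$\tfrac12\le2d\sqrt{2\,e_\gamma(\mathcal U)\,pb(f)}$$
for every subordinate partition of unity $f$, which gives (1.7). $\square$
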